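\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}{Corollary}[mainthm]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\sA}{\mathscr A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\RG}{\mathbb R\Gamma}
\newcommand{\Loc}{\operatorname{Loc}}
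\newcommand{\LL}{\mathbb L\!\operatorname{Loc}}
\newcommand{\RHom}{\mathbb R\!\operatorname{Hom}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\Lot}{\otimes^{L}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\Large\bf Localization loci of quantized symplectic resolutions}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
We prove that derived localization holds for a quantization of an arbitrary conical symplectic resolution if and only if its section ring has finite global dimension, and that the exceptional periods form a finite union of rational affine subspaces. In the same generality, the periods at which the sections functor is not exact form a union of rational hyperplanes. Combining these results with an argument about traces, we prove the localization conjecture of Braden, Proudfoot and Webster for all quiver varieties of Dynkin type and for all symplectic resolutions of symmetric powers of Kleinian singularities.
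\end{quote}}

\section{Introduction}

\begin{quote}
\textsl{We cannot prove either of the conjectures in the general situation.}

\hfill --Ivan Losev, {\em Localization theorems for quantized symplectic resolutions} \cite{L4}
\end{quote}

The Beilinson--Bernstein theorem \cite{BB} has two hypotheses. Dominance of the parameter makes the sections functor exact, and regularity makes it a derived equivalence. This paper is about what these two conditions become when the cotangent bundle of the flag variety is replaced by an arbitrary conical symplectic resolution $\fM$.

The quantizations $\cD_\lambda$ of $\fM$ are indexed by their periods $\lambda\in\fc:=H^2(\fM;\C)$. Let $A_\lambda$ be the section ring of $\cD_\lambda$, and let $\Gamma$ be the sections functor from $\cD_\lambda$-modules to $A_\lambda$-modules. We study three subsets of $\fc$:
\begin{itemize}
\item the set $\Sigma$ where $\RG$ is not an equivalence of bounded derived categories, that is, where {\bf derived localization} fails;
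\item the set $\Xi$ where $\Gamma$ is not exact;
\item the set $\Lambda=\fc\smallsetminus(\Sigma\cup\Xi)$ where $\Gamma$ is an equivalence, that is, where {\bf localization} holds.
\end{itemize}
Braden, Proudfoot and Webster showed that, for an ample class $\eta$, every line $\lambda+\C\eta$ meets $\Sigma$ in a finite set, and that $\lambda+k\eta\in\Lambda$ for integers $k\gg0$ \cite[Theorem A and Corollary B.1]{BPW}. Their {\bf localization conjecture} \cite[\S4.2]{BPW} says that
\begin{equation}\label{conj}
\fc\smallsetminus\Lambda=\bigcup_{i=1}^r D_{x_i,a_i},\qquad\text{where}\quad D_{x,a}:=\{\lambda\mid x(\lambda)-a\in\Z_{\le0}\},
\end{equation}
for some effective classes $x_i\in H_2(\fM;\Z)$ and rational numbers $a_i$.

For suitable Hamiltonian reductions, McGerty and Nevins proved that derived localization is equivalent to finiteness of the global dimension of $A_\lambda$ \cite{MN1}, and gave a sufficient condition for exactness \cite{MN2}. Losev proved localization theorems away from an unspecified finite collection of hyperplanes \cite{L3}. In \cite[\S1.2]{L4}, following \cite{BL,MN1}, he conjectured that the global dimension criterion is always valid and that $\Sigma$ is a union of hyperplanes. There he proved the criterion, and a sufficient condition for exactness, when $\fM$ has a tilting generator with a summand of rank one. He also determined $\Lambda$ for quiver varieties of finite and affine type $A$. The earlier cases are surveyed in \cite[\S1.3]{L4}.

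Section \ref{sec:prelim} contains the background that we need. In particular, Namikawa's finite arrangement of walls in $\fc$ gives a finite set $\Delta$ of primitive classes in $H_2(\fM;\Z)$, each positive on the ample cone. For $\alpha\in\Delta$, put $H_{\alpha,a}:=\{\lambda\mid\alpha(\lambda)=a\}$. A {\bf rational flat} is an intersection of one or more hyperplanes $H_{\alpha,a}$ with $a\in\Q$. We prove the first part of the following theorem in Section \ref{sec:derived} and the second in Section \ref{sec:loci}.

\begin{mainthm}\label{A}
Let $\fM$ be any conical symplectic resolution.
\begin{enumerate}
\item Derived localization holds at $\lambda$ if and only if $A_\lambda$ has finite global dimension. In particular, $\Sigma$ does not depend on the choice of resolution.
\item The set $\Sigma$ is equal to a finite union of rational flats.
\end{enumerate}
\end{mainthm}

Part 1 is the first of the conjectures in \cite[\S1.2]{L4}. In Section \ref{sec:purity} we prove our main technical result, Theorem \ref{purity}: the periods at which a quantized anti-nef line bundle has higher cohomology form a finite union of rational hyperplanes. The proof compares $\fM$ with the resolution in the opposite chamber and uses the semismallness of both. In Section \ref{sec:loci} we deduce the following.

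\begin{mainthm}\label{B}
Let $\fM$ be any conical symplectic resolution. Then $\Xi$ is a union of hyperplanes $H_{\alpha,a}$ with $\alpha\in\Delta$ and $a\in\Q$. There are finitely many $\alpha_i\in\Delta$ and $a_i\in\Q$ such that
\[\fc\smallsetminus\Lambda=\Sigma\cup\bigcup_i D_{\alpha_i,a_i}.\]
\end{mainthm}

Thus $\Lambda$ always has the shape predicted by \eqref{conj}, apart from finitely many rational flats. In Section \ref{sec:traces} we control the flats of codimension at least two by a determinant built from traces. This requires a bound on Poisson homology conjectured by Etingof and Schedler \cite{ES1}. In Section \ref{sec:quivers} we prove that bound for Dynkin quivers and obtain the next result.

\begin{mainthm}\label{C}
The localization conjecture \eqref{conj} holds if $\fM$ is a smooth Nakajima quiver variety of type $A$, $D$ or $E$, with any dimension vector and framing. It also holds if $\fM$ is a projective symplectic resolution of $\Sym^m(\C^2/G)$, for any nontrivial finite subgroup $G\subset\operatorname{SL}(2;\C)$.
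\end{mainthm}

\begin{maincor}\label{C1}
In these cases $\Sigma$ is a finite union of rational hyperplanes. In particular, the aspherical locus of a wreath product symplectic reflection algebra is a finite union of hyperplanes.
\end{maincor}

The new cases here are those of types $D$ and $E$. The absence of components of higher codimension was conjectured by Etingof \cite[\S5]{Et} for wreath products and by Bezrukavnikov and Losev \cite{BL} for quiver varieties. Which hyperplanes occur is a question about slices with one parameter, for which we refer to \cite{L4}.

We do not prove \eqref{conj} for every $\fM$. The bound on Poisson homology fails for some quivers with loops \cite[Remark 2.15]{Ts}, so our method cannot cover all cases. Example \ref{orbifold} shows that \eqref{conj} is false if $\fM$ is allowed to have terminal quotient singularities.

\section{Resolutions and their quantizations}\label{sec:prelim}

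\subsection{Walls and chambers}
Let $\nu\colon\fM\to\fM_0$ be a conical symplectic resolution of dimension $2d$, with contracting action of $\bS=\C^\times$ of weight $n$ \cite[\S2]{BPW}. The map $\nu$ is semismall:
\begin{equation}\label{semismall}
\dim\{y\in\fM_0\mid\dim\nu^{-1}(y)\ge i\}\le 2d-2i.
\end{equation}
We identify $\operatorname{Pic}(\fM)$ with the lattice $\fc_\Z=H^2(\fM;\Z)$, write $\cL_\chi$ for the line bundle with class $\chi$, and regard homology classes as linear functions on $\fc$. We fix an ample class $\eta\in\fc_\Z$. A statement holds at a {\bf very general} point if it holds outside a countable union of proper closed subsets.

Let $\sM\to\fc$ be the universal Poisson deformation and $\sN$ its affinization, with fibers $\sM_\zeta$ and $\sN_\zeta$. Line bundles extend uniquely to $\sM$. By results of Namikawa (see \cite[\S2.3]{BPW}), $\sM_\zeta$ is affine exactly when $\zeta$ avoids a finite set of rational linear hyperplanes, the {\bf walls}. Every chamber of this arrangement is the ample cone of a conical symplectic resolution of $\fM_0$, once the identification of its second cohomology with $\fc$ is twisted by the Weyl group. The corresponding universal deformations are small resolutions of the same variety $\sN$. All of these smooth varieties have trivial canonical bundle, so their nef line bundles are semiample and have no higher cohomology.

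Let $\Delta$ be the set of primitive integral equations of the walls that are positive on $\eta$. The symplectic form of $\sM_\zeta$ has class $\zeta$, so every complete curve in $\sM_\zeta$ is orthogonal to $\zeta$. For very general $\zeta\in\alpha^\perp$, the classes of these curves are therefore positive multiples of $\alpha$. In particular, some positive multiple of $\alpha$ is effective.

\subsection{Translation bimodules}
Let $\fp\subset\fc$ be an affine subspace, possibly a point, with direction $\fp_0$. Specializing the canonical quantization of $\sM$ gives a quantization $\cD_\fp$ of $\sM_{\fp_0}:=\sM\times_\fc\fp_0$. Modules over $\cD_\fp$ are always good and $\bS$-equivariant \cite[\S4]{BPW}. We write $\Gamma$ and $H^i$ for their invariant sections and cohomology.

The ring $A_\fp=\Gamma(\cD_\fp)$ is independent of the chamber, and we put $\sA=A_\fc$. The associated graded ring of $A_\fp$ is $\C[\sN_{\fp_0}]$, which is Gorenstein with rational singularities. The functor $\Gamma$ has left adjoint $\Loc=\cD_\fp\otimes_{A_\fp}-$, and $\RG\circ\LL$ is the identity. Since $\cD_\fp^{\rm op}\cong\cD_{-\fp}$, every statement about left modules has a version for right modules.

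For $\chi\in\fc_\Z$, let $\cT^+_{\fp,\chi}$ be the $\cD_{\fp+\chi}$-$\cD_\fp$ bimodule quantizing $\cL_\chi$, and let $\cT^-_{\fp,\chi}=\cT^+_{\fp+\chi,-\chi}$ be its inverse \cite[\S5.1]{BPW}. Put $T^\pm_{\fp,\chi}=\Gamma(\cT^\pm_{\fp,\chi})$. We regard all of these as families over $\fp$, so that the derived fiber of $\RG(\cT^\pm_{\fp,\chi})$ at $\lambda$ is $\RG(\cT^\pm_{\lambda,\chi})$. For an $A_\lambda$-module $M$ we have
\begin{equation}\label{proj}
\RHom(\cT^-_{\lambda,\chi},\LL M)\cong\RG(\cT^+_{\lambda,\chi}\otimes\LL M)\cong\RG(\cT^+_{\lambda,\chi})\Lot_{A_\lambda}M.
\end{equation}
We will use the following known facts.
\begin{itemize}
\item[(Q1)] Let $\cN$ be a $\cD_\fp$-module with a lattice whose classical limit is $\overline\cN$. Then $H^i(\cN)$ has a good filtration with $\operatorname{gr}H^i(\cN)$ a subquotient of $H^i(\overline\cN)$. If $H^1(\overline\cN)=0$, then $\operatorname{gr}\Gamma(\cN)=\Gamma(\overline\cN)$. For $k\gg0$, the module $\cT^+_{\fp,k\eta}\otimes\cN$ is generated by its sections and has no higher cohomology. Ext groups of good modules are the same in the category of good modules and in that of all modules, and they vanish above a fixed degree \cite[\S\S4.3, 5.2]{BPW}.
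\item[(Q2)] If $\fp_0$ is not contained in a wall, the various $\sM_{\fp_0}$ agree outside codimension two, and $T^\pm_{\fp,\chi}$ is independent of the chamber \cite[\S6.3]{BPW}, \cite[\S2.4]{L2}. Computing in a chamber where $\chi$ is nef, we get $\operatorname{gr}T^+_{\fc,\chi}=\Gamma(\sM;\cL_\chi)$ for every $\chi$.
\item[(Q3)] For every $\lambda$, we have $\lambda+k\eta\in\Lambda$ for all integers $k\gg0$ \cite[Corollary B.1]{BPW}.
\end{itemize}
By the last part of (Q1), $\Gamma$ is exact if and only if no module has higher cohomology.

\subsection{Supports}
The bimodules $H^i(\cT^\pm_{\fp,\chi})$ are Harish-Chandra, and this property passes to subquotients and Tor groups. For a Harish-Chandra bimodule $N$, let $\Supp N\subset\fc$ be the set of points at which its fiber is nonzero. Losev proved that $\Supp N$ is closed, and that its asymptotic cone is the image in $\fc$ of the support of $\operatorname{gr}N$; see \cite[Proposition 2.6]{L1} and \cite[\S2.4]{L2}.

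\begin{lemma}\label{nak}
The set $\Supp N$ is the zero locus of the annihilator of $N$ in $\C[\fc]$. If $C$ is a bounded above complex of $\C[\fp]$-modules whose cohomology groups are iterated extensions of Harish-Chandra bimodules, then for every $m$,
\[\{\lambda\in\fp\mid H^i(C\Lot\C_\lambda)\ne0\text{ for some }i\ge m\}=\bigcup_{i\ge m}\Supp H^i(C),\]
and this set is closed.
\end{lemma}
\begin{proof}
Let $\mathfrak q$ be a minimal prime over the annihilator. The localization $N_{\mathfrak q}$ is nonzero and killed by a power of $\mathfrak q$, so $(N/\mathfrak qN)_{\mathfrak q}\neq0$. By generic freeness, $\Supp N$ contains a dense subset of the zero locus of $\mathfrak q$, and hence all of it. This proves the first claim. Consequently the fiber of $N$ at $\lambda$ vanishes only if its localization at $\lambda$ does. This property passes to extensions. For the second claim, apply it to the top nonzero cohomology group of the localization of $C$ at $\lambda$.
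\end{proof}

For $\chi\in\fc_\Z$, put
\[K_\chi:=\{\lambda\in\fc\mid H^i(\cT^-_{\lambda,\chi})\ne0\text{ for some }i>0\}.\]

\begin{lemma}\label{direction}
The set $K_\chi$ is a proper closed subset of $\fc$. Any hyperplane contained in it has the form $H_{\alpha,a}$ with $\alpha\in\Delta$, $a\in\C$ and $\alpha(\chi)>0$.
\end{lemma}
\begin{proof}
By Lemma \ref{nak}, $K_\chi=\bigcup_{i>0}\Supp H^i(\cT^-_{\fc,\chi})$. If $\cL_{-\chi}$ is nef on $\sM_\zeta$, then it has no higher cohomology there, so its higher direct images on $\sN$ vanish near $\sN_\zeta$. By (Q1), $\zeta$ is then outside the asymptotic cone of $K_\chi$. This applies to every $\zeta$ off the walls, and to very general $\zeta\in\alpha^\perp$ when $\alpha(\chi)\le0$.
\end{proof}

\section{Derived localization}\label{sec:derived}

\subsection{Duality}
The idea of deducing a derived equivalence from duality and indecomposability is taken from \cite{BMR} and \cite{MN1}. The duality statement that we need can be checked in the classical limit, which is why no presentation of $\fM$ as a quotient is required.

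\begin{proposition}\label{duality}
For every bounded complex $\cN$ of $\cD_\fp$-modules, the functor $\RG$ induces an isomorphism
\[\RHom_{\cD_\fp}(\cN,\cD_\fp)\longrightarrow\RHom_{A_\fp}(\RG\cN,A_\fp).\]
\end{proposition}
\begin{proof}
We may assume that $\cN$ is a single module. Let $\cD(0)\subset\cD_\fp$ be the standard lattice over $\C[[\hbar]]$, where $\hbar=h^{1/n}$, and choose a coherent lattice $\cN(0)\subset\cN$. In this proof only, we take all sections rather than invariant ones. The ring $R=\RG(\cD(0))$ is Noetherian and $\hbar$-adically complete. Consider the natural map
\[\phi\colon\RHom_{\cD(0)}(\cN(0),\cD(0))\longrightarrow\RHom_R(\RG\cN(0),R).\]
Coherent $\cD(0)$-modules have finitely generated cohomology \cite[\S4.3]{BPW}. Hence each cohomology group on either side is a finitely generated right $R$-module. The derived reduction of $\phi$ modulo $\hbar$ is the natural map
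\[\RHom_{\sM_{\fp_0}}(\overline\cN,\cO)\longrightarrow\RHom_{\sN_{\fp_0}}(\mathbb R\nu_*\overline\cN,\cO).\]
Both varieties have trivial dualizing sheaf, and the trace map for $\nu$ is an isomorphism because the singularities are rational. So this map is an isomorphism by Grothendieck duality. Thus $\hbar$ acts invertibly on the cohomology of the cone of $\phi$, which vanishes by Nakayama's lemma. Now invert $\hbar$ and take $\bS$-invariants.
\end{proof}

\subsection{Global dimension}
Write $\langle\cD_\lambda\rangle$ for the thick subcategory of the bounded derived category generated by $\cD_\lambda$. The next result contains the first part of Theorem \ref{A}.

\begin{theorem}\label{gldim}
The following are equivalent.
\begin{enumerate}
\item[(a)] The ring $A_\lambda$ has finite global dimension.
\item[(b)] We have $\cT^-_{\lambda,k\eta}\in\langle\cD_\lambda\rangle$ for all $k\ge1$.
\item[(c)] Derived localization holds at $\lambda$.
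\end{enumerate}
\end{theorem}
\begin{proof}
Assume (a). Put $\cN=\cT^-_{\lambda,k\eta}$ and form the triangle $\LL\RG\cN\to\cN\to\mathcal K$. Its first term lies in $\langle\cD_\lambda\rangle$, and $\RG\mathcal K=0$. By Proposition \ref{duality}, $\RHom(\mathcal K,\cD_\lambda)=0$, so the triangle splits. The endomorphism ring of $\cN$ is $A_{\lambda+k\eta}^{\rm op}$, which is a domain, so one of the two summands vanishes. Since $\RHom(\cN,\cD_\lambda)=T^+_{\lambda,k\eta}\ne0$, Proposition \ref{duality} also gives $\RG\cN\ne0$. Hence $\mathcal K=0$, and (b) holds.

Assume (b). Each $T^+_{\lambda,k\eta}=\RHom(\cT^-_{\lambda,k\eta},\cD_\lambda)$ is then a right $A_\lambda$-module of finite projective dimension. This dimension is at most $2d$, since $\operatorname{gr}A_\lambda$ is Gorenstein of dimension $2d$. For a finitely generated module $M$, the complex \eqref{proj} with $\chi=k\eta$ therefore lies in degrees $\ge-2d$ for every $k$. By (Q1), so does $\LL M$. Thus $\LL$ preserves boundedness. If $\mathcal K$ is bounded and $\RG\mathcal K=0$, then (b) gives $\RG(\cT^+_{\lambda,k\eta}\otimes\mathcal K)=0$ for all $k\geq1$, and so $\mathcal K=0$. Applying this to the cone of the counit proves (c).

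Assume (c). Let $M$ be finitely generated, and let $\Omega$ be its $m$-th syzygy in a resolution by free modules of finite rank. Since $\LL M$ is bounded, $\LL\Omega$ is a single sheaf for $m\gg0$. By (Q1),
\[\Ext^m(M,\Omega)=\Ext^m(\LL M,\LL\Omega)=0\]
for $m\gg0$. So $M$ has finite projective dimension, which is again at most $2d$.
\end{proof}

\begin{lemma}\label{projective}
Suppose that $\chi$ is nef and $\lambda\notin K_\chi$. If $\lambda+\chi\notin\Sigma$, then $T^+_{\lambda,\chi}$ is a projective left $A_{\lambda+\chi}$-module, with dual $T^-_{\lambda,\chi}$ and endomorphism ring $A_\lambda^{\rm op}$. If $\lambda\notin\Sigma$, then it is a projective right $A_\lambda$-module with endomorphism ring $A_{\lambda+\chi}$.
\end{lemma}
\begin{proof}
We have $T^+_{\lambda,\chi}=\RG(\cT^+_{\lambda,\chi})$. By Proposition \ref{duality}, its derived dual on either side is $\RG(\cT^-_{\lambda,\chi})=T^-_{\lambda,\chi}$. A finitely generated module of finite projective dimension with no higher Ext into the ring is projective. By derived localization, its endomorphisms are those of $\cT^+_{\lambda,\chi}$.
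\end{proof}

\subsection{Variation of the period}

\begin{lemma}\label{resolve}
For nef $\chi$ there is an integer $m$ such that, for every $\lambda$, the module $\cD_\lambda$ lies in the thick subcategory generated by the $\cT^-_{\lambda,j\chi}$ with $1\le j\le m$.
\end{lemma}
\begin{proof}
A power of $\cL_\chi$ is the pullback of an ample bundle along an equivariant contraction $f\colon\sM\to\sM'$ over $\sN$ with $\mathbb Rf_*\cO=\cO$. Let $\mathcal E$ be a $\cD_\fc$-module with a lattice whose classical limit is $f^*E$, for a vector bundle $E$. For a suitable $j\ge1$, the bundle $f^*E\otimes\cL_{j\chi}$ is globally generated and has no higher cohomology. Lifting homogeneous generators gives a surjection onto $\mathcal E$ from a finite sum of copies of $\cT^-_{\fc,j\chi}$. Its kernel is of the same kind as $\mathcal E$.

Start with $\cD_\fc$, repeat this $s>\dim\sM$ times, and specialize at $\lambda$. The resulting extension class lies in $H^s$ of the last kernel, which is zero. Hence $\cD_\lambda$ is a summand, in the derived category, of the truncated resolution.
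\end{proof}

\begin{proposition}\label{closed}
The set $\Sigma$ is a proper closed subset of $\fc$.
\end{proposition}
\begin{proof}
It is proper by (Q3). Apply Lemma \ref{resolve} to right modules with $\chi=\eta$, dualize, and translate. We obtain an $m$ such that, for all $\lambda$ and $k$, the module $\cT^-_{\lambda,k\eta}$ lies in the thick subcategory generated by the $\cT^-_{\lambda,(k-j)\eta}$ with $1\le j\le m$. So condition (b) of Theorem \ref{gldim} need only be checked for $1\le k\le m$.

Let $C_k$ be the cone of the multiplication map $T^+_{\fc,k\eta}\Lot_\sA\RG(\cT^-_{\fc,k\eta})\to\sA$, and put $\cN=\cT^-_{\lambda,k\eta}$. By \eqref{proj}, the derived fiber of $C_k$ at $\lambda$ is the cone of
\[\RHom(\cN,\LL\RG\cN)\longrightarrow\RHom(\cN,\cN).\]
It vanishes if $\lambda\notin\Sigma$. Conversely, if its $H^0$ vanishes, then the identity of $\cN$ factors through $\LL\RG\cN$, a bounded above complex of free modules of finite rank. It then factors through a finite stupid truncation, so $\cN\in\langle\cD_\lambda\rangle$. Therefore $\Sigma$ is the set of $\lambda$ such that $H^i(C_k\Lot\C_\lambda)\ne0$ for some $i\ge0$ and $1\le k\le m$. This is closed by Lemma \ref{nak}.
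\end{proof}

\section{Cohomology of quantized line bundles}\label{sec:purity}

\subsection{Purity}

\begin{proposition}\label{codim}
If $\chi$ is nef, then every irreducible component of $K_\chi$ has codimension one.
\end{proposition}
\begin{proof}
Suppose that some component has codimension at least two, and choose a point $\lambda$ that lies on this component only. Let $\fp$ be a general affine plane through $\lambda$. Then $\lambda$ is isolated in $K_\chi\cap\fp$, and $\fp_0$ is not contained in a wall.

Put $B=A_{\fp+\chi}$, and write $(-)^\vee=\RHom(-,B)$ for both left and right modules. By the dimension of a finitely generated module $N$ we mean that of its associated variety. Since $\operatorname{gr}B$ is Gorenstein of dimension $2d+2$, we have $N^{\vee\vee}\cong N$. Moreover, $\Ext^p(N,B)$ vanishes for $p<2d+2-\dim N$, has dimension $\dim N$ for $p=2d+2-\dim N$, and has smaller dimension for larger $p$ \cite{Bj}.

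Let a prime denote the corresponding object for the chamber opposite to the ample cone of $\fM$; the class $-\chi$ is nef there. Omit the subscripts $\fp,\chi$. By (Q1) and (Q2), we have $T^+=\RG(\cT^+)$ and $T^-=\RG(\cT'^-)$. Proposition \ref{duality}, used once on each resolution, gives
\[(T^+)^\vee\cong\RG(\cT^-)\qquad\text{and}\qquad(T^-)^\vee\cong\RG(\cT'^+).\]
Let $C=\tau_{\ge1}\RG(\cT^-)$. The dual of the triangle $T^-\to(T^+)^\vee\to C$ is a triangle $C^\vee\to T^+\to\RG(\cT'^+)$. Hence
\begin{equation}\label{compare}
H^j(\cT'^+)\cong H^{j+1}(C^\vee)\qquad\text{for }j\ge1.
\end{equation}

For $i,j\ge1$, let $E^i$ and $F^j$ be the localizations at $\lambda$ of $H^i(\cT^-)$ and $H^j(\cT'^+)$. By Lemma \ref{nak}, the $E^i$ are not all zero, and they are killed by a power of the maximal ideal of $\lambda$. By \eqref{compare}, so are the $F^j$. They are therefore quotients of the unlocalized modules, and their associated varieties lie in the central fiber $\fM_0$. An $i$-th higher direct image of a coherent sheaf is supported where the fibers have dimension at least $i$. So (Q1) and \eqref{semismall}, for the two resolutions, give
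\begin{equation}\label{bounds}
\dim E^i\le2d-2i\qquad\text{and}\qquad\dim F^j\le2d-2j.
\end{equation}

Choose $i$ so that $e=\dim E^i$ is maximal. Consider the spectral sequence with terms $\Ext^p(E^q,B)$ that converges to the localization of $H^{p-q}(C^\vee)$. Modulo modules of dimension less than $e$, it is concentrated in the single column $p=2d+2-e$, and its term with $q=i$ is nonzero. Put $j=2d+1-e-i$, which is positive by \eqref{bounds}. Then \eqref{compare} shows that $\dim F^j=e$. Adding the two inequalities in \eqref{bounds} yields
\[2e\le4d-2(i+j)=2e-2,\]
a contradiction.
\end{proof}

\subsection{Rationality}
We use the following form of the index theorem of Bressler, Nest and Tsygan \cite{BNT}. Take a quantization with period $h\theta$ of a smooth symplectic variety $\mathfrak X$. Let $\mathcal F$ be the reduction modulo $h$ of a coherent $h$-flat module with support $Z$. Then the class
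\[\operatorname{ch}_Z(\mathcal F)\,\widehat A\,e^{\pm\theta}\in H^*_Z(\mathfrak X;\C)\]
vanishes in degrees greater than $\dim_\C\mathfrak X$, since it comes from the negative cyclic homology of the quantization. Here $\widehat A$ is $1$ plus terms of degree at least $4$, and the sign, which depends on conventions, will not matter. This vanishing has also been exploited in \cite{Bar} and \cite{MD}.

If $Z$ is Lagrangian, the leading term of $\operatorname{ch}_Z(\mathcal F)$ is the support cycle $[\mathcal F]$, in degree $\dim_\C\mathfrak X$. Vanishing in the next even degree shows that
\begin{equation}\label{index}
\theta\cap[\mathcal F]\in H^{BM}_*(Z;\Q).
\end{equation}

\begin{proposition}\label{rational}
If $\lambda\in K_\chi$, then $x(\lambda)\in\Q$ for some $x\in H_2(\fM;\Z)$ with $x(\eta)>0$.
\end{proposition}
\begin{proof}
Let $E=H^i(\cT^-_{\lambda,\chi})$ be nonzero, with $i>0$. It is a module over the section ring of the quantization of $\fM\times\fM$ with period $\theta=(\lambda,-\lambda-\chi)$. Its associated variety is a proper subvariety of the diagonal of $\fM_0\times\fM_0$. Since $\RG\LL E=E$, the complex $\LL E$ has a nonzero cohomology sheaf. Let $\mathcal F$ be the reduction of a lattice in that sheaf, and let $Z$ be its support. Then $Z\subset\fM\times_{\fM_0}\fM$, and $Z$ does not dominate $\fM_0$. By Gabber's theorem and \eqref{semismall}, $Z$ is Lagrangian of pure dimension $2d$.

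Let $W$ be a component of maximal dimension of the image of $Z$ in $\fM_0$. By \eqref{semismall}, its codimension is an even number $2q>0$. Moreover, the fiber of $[\mathcal F]$ over a general point $y\in W$ is a nonempty sum $\sum m_s[F_s\times F'_s]$, where $m_s>0$ and $F_s,F'_s$ are $q$-dimensional components of $\nu^{-1}(y)$.

Cap the class \eqref{index} with $\eta^{q-1}\boxtimes\eta^q$ and push it forward to the image of $Z$. The coefficient of $[W]$ is rational, and it equals
\[\sum_s m_s\Big(\int_{F_s}\lambda\,\eta^{q-1}\Big)\Big(\int_{F'_s}\eta^q\Big);\]
the second component of $\theta$ contributes nothing, for reasons of degree. This sum is an integral linear function of $\lambda$, and it is positive at $\eta$.
\end{proof}

\begin{theorem}\label{purity}
If $\chi$ is nef, then $K_\chi$ is a finite union of hyperplanes $H_{\alpha,a}$ with $\alpha\in\Delta$, $a\in\Q$ and $\alpha(\chi)>0$.
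\end{theorem}
\begin{proof}
Each component is a hypersurface by Proposition \ref{codim}. By Proposition \ref{rational} it is covered by countably many rational hyperplanes, so it is one of them. Now apply Lemma \ref{direction}.
\end{proof}

\section{The localization loci}\label{sec:loci}

\subsection{The derived locus}

\begin{proof}[Proof of Theorem \ref{A}]
It remains to prove the second part. Let $Z$ be a component of the closed set $\Sigma$. Choose $\lambda\in Z$ that lies on no other component, and on no rational hyperplane that does not contain $Z$. Let $F\subset\fc$ be the common kernel of those $\alpha\in\Delta$ with $\alpha(\lambda)\in\Q$. Then $Z\subset\lambda+F$. We claim that $\lambda+F\subset\Sigma$. This gives $Z=\lambda+F$, which is a rational flat because $\Sigma\ne\fc$.

If the claim fails, there is a class $\chi\in F\cap\fc_\Z$ such that the line $\lambda+\C\chi$ meets $\Sigma$ in a finite set. Since $\Sigma$ does not depend on the chamber, we may assume that $\chi$ is nef. After replacing $\chi$ by a multiple, we may assume that $\mu:=\lambda-\chi\notin\Sigma$ and that $\bigoplus_{j\ge0}\Gamma(\fM;\cL_{j\chi})$ is generated in degree one over $\C[\fM]$.

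If $\alpha(\chi)\ne0$, then $\alpha(\mu)\notin\Q$. By Theorem \ref{purity}, $\mu\notin K_{j\chi}$ for all $j\ge1$. By Lemma \ref{projective}, each $T^+_{\mu,j\chi}$ is a projective right $A_\mu$-module.

Suppose that $M$ is finitely generated and $T^+_{\mu,\chi}\otimes M=0$. By (Q1), the multiplication maps
\[T^+_{\mu+\chi,(j-1)\chi}\otimes T^+_{\mu,\chi}\longrightarrow T^+_{\mu,j\chi}\]
are surjective, so $T^+_{\mu,j\chi}\Lot M=0$ for all $j\ge1$. By \eqref{proj} and Lemma \ref{resolve}, we get $M=\RHom(\cD_\mu,\LL M)=0$. Thus $T^+_{\mu,\chi}$ is a projective generator. Its endomorphism ring $A_\lambda$ is therefore Morita equivalent to $A_\mu$ and has finite global dimension. This contradicts $\lambda\in\Sigma$.
\end{proof}

\subsection{The abelian locus}
Every $\cD_\lambda$-module is a quotient of a finite sum of modules $\cT^-_{\lambda,k\eta}$ with $k\ge1$. If none of these has higher cohomology, then descending induction on the degree shows that no module does. Hence
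\begin{equation}\label{Xi}
\Xi=\bigcup_{k\ge1}K_{k\eta}.
\end{equation}
It follows that $\fc\smallsetminus\Lambda$ is a countable union of rational flats. Call a hyperplane {\bf bad} if it is disjoint from $\Lambda$. Bad hyperplanes have the form $H_{\alpha,a}$ with $a\in\Q$. A very general point of any other hyperplane lies in $\Lambda$.

\begin{lemma}\label{finite}
For each $\alpha\in\Delta$, the set of $a$ such that $H_{\alpha,a}$ is bad is bounded above and has finite image in $\Q/\Z$.
\end{lemma}
\begin{proof}
Let $H$ be bad. By (Q3), there is a largest $j\ge0$ such that $H'=H+j\eta$ is bad. It suffices to show that $H'$ is one of the finitely many hyperplanes in $\Sigma\cup K_\eta$. If it is not, choose $\lambda\in H'$ with $\lambda\notin\Sigma\cup K_\eta$ and $\lambda+\eta\in\Lambda$. The equivalence $\Gamma(\cT^+_{\lambda,\eta}\otimes-)$ takes $\cD_\lambda$ to $T^+_{\lambda,\eta}$, which is projective by Lemma \ref{projective}. So $\lambda\notin\Xi$, and thus $\lambda\in\Lambda$, a contradiction.
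\end{proof}

\begin{lemma}\label{monotone}
Suppose that $H_{\alpha,a}$ is not bad, and let $\chi\in\fc_\Z$ satisfy $\alpha(\chi)\ge0$.
\begin{enumerate}
\item The hyperplane $H_{\alpha,a}+\chi$ is not contained in $\Xi$.
\item If $\cL_\chi$ is globally generated on $\sM_\zeta$ for very general $\zeta\in\alpha^\perp$, then $H_{\alpha,a}+\chi$ is not bad.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu\in H_{\alpha,a}$ be very general. Then $\mu\in\Lambda$, and $\mu+\chi\notin K_{-\chi}$ by Lemma \ref{direction}. The latter says that $\cT^+_{\mu,\chi}$ has no higher cohomology. Every $\cD_{\mu+\chi}$-module has the form $\cT^+_{\mu,\chi}\otimes\Loc M$. By \eqref{proj}, its derived sections are $T^+_{\mu,\chi}\Lot M$, which has no cohomology in positive degrees. This proves part 1.

For part 2, we must also show that $T^+_{\mu,\chi}\otimes M\ne0$ whenever $M\ne0$. The higher direct images of $\cL_\chi$ vanish near $\sN_\zeta$, so its sections on $\sM_\zeta$ extend to $\sM$. Its base locus in $\sM$ is therefore disjoint from $\sM_\zeta$. Choose $\psi$ so ample that $\psi+\chi$ is very ample and the cokernel of
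\[\Gamma(\sM;\cL_\psi)\otimes\Gamma(\sM;\cL_\chi)\longrightarrow\Gamma(\sM;\cL_{\psi+\chi})\]
is supported on the image of this base locus. Let $J$ be the cokernel of $T^+_{\fc,\psi}\otimes T^+_{\fc,\chi}\to T^+_{\fc,\psi+\chi}$. By (Q2), $\operatorname{gr}J$ is a quotient of the classical cokernel. So $\zeta$ is not in the asymptotic cone of $\Supp J$, and $\Supp J$ contains no hyperplane parallel to $\alpha^\perp$. For very general $\mu$, the map
\[T^+_{\mu+\chi,\psi}\otimes T^+_{\mu,\chi}\otimes M\longrightarrow T^+_{\mu,\psi+\chi}\otimes M=\Gamma(\cT^+_{\mu,\psi+\chi}\otimes\Loc M)\]
is thus surjective for all $M$. The sheaf on the right is generated by its sections, because both factors are. Hence the target is nonzero if $M$ is.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The first statement follows from \eqref{Xi} and Theorem \ref{purity}. Group the hyperplanes $H_{\alpha,a}\subset\Xi$ according to $\alpha$ and the class of $a$ in $\Q/\Z$. By Lemma \ref{finite}, there are finitely many groups, and each has a member $H_{\alpha_i,a_i}$ with $a_i$ maximal. Then $\Xi\subset\bigcup D_{\alpha_i,a_i}$. Since $\alpha_i$ is primitive, part 1 of Lemma \ref{monotone} shows that $H_{\alpha_i,a_i-m}$ is bad for every integer $m\ge0$. Thus $D_{\alpha_i,a_i}$ is disjoint from $\Lambda$.
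\end{proof}

\section{Traces}\label{sec:traces}

\subsection{A determinant}
For an algebra $A$, put $HH_0(A)=A/[A,A]$. For an affine Poisson variety $Y$, put $HP_0(Y)=\C[Y]/\{\C[Y],\C[Y]\}$. We say that $\fM$ satisfies the {\bf Etingof--Schedler bound} if
\[\dim HP_0(\fM_0)\le\dim H^{2d}(\fM;\C).\]
The following consequence is essentially contained in \cite[\S1.3]{ES1}.

\begin{lemma}\label{free}
If $\fM$ satisfies this bound, then $HH_0(\sA)$ is a free $\C[\fc]$-module of rank $b=\dim H^{2d}(\fM;\C)$.
\end{lemma}
\begin{proof}
Let $R$ be the uncompleted Rees algebra of $\sA$, and consider the graded $\C[\fc][\hbar]$-module $V=R/h^{-1}[R,R]$. Its fiber at the origin is $HP_0(\fM_0)$, so it is generated by $b$ elements. Let $\zeta$ be off the walls. Specializing $V$ at $\zeta$, completing, and inverting $\hbar$ gives $HH_0$ of a deformation quantization of the smooth affine variety $\sM_\zeta$. This is $H^{2d}(\sM_\zeta;\C)((\hbar))$ \cite{NT}, which has dimension $b$. Hence any relation among the generators vanishes at all such $\zeta$, and $V$ is free. Now set $\hbar=1$.
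\end{proof}

Suppose that $\fM$ has {\bf conical slices}. This means that the formal slice to the symplectic leaf through any $y\in\fM_0$, together with its resolution, is the completion of a conical symplectic resolution $\underline\fM$. Let $\underline\sA$ be the pullback to $\fc$ of the universal section ring of $\underline\fM$.

Losev \cite[\S3]{L2} constructs a restriction functor $N\mapsto N_\dagger$ from Harish-Chandra $\sA$-bimodules to Harish-Chandra $\underline\sA$-bimodules; for quiver varieties it appears in \cite{BL}. It is exact, $\C[\fc]$-linear and monoidal. If $N$ is a bimodule over a single $A_\mu$ and the leaf of $y$ is open in its associated variety, then $N_\dagger$ is nonzero and finite-dimensional.

Traces were used to study Morita equivalences of Cherednik algebras in \cite{BEG}. Here they supply a local equation for $\Sigma$.

\begin{proposition}\label{det}
Suppose that $\fM$ has conical slices, all of which satisfy the Etingof--Schedler bound. Then every $\lambda\in\Sigma\smallsetminus\Xi$ lies on a hyperplane contained in $\Sigma$.
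\end{proposition}
\begin{proof}
Choose an ample $\chi$ with $\lambda+\chi\in\Lambda$. Put $T^\pm=T^\pm_{\fc,\chi}$. Let $\mathscr B$ denote $\sA$, regarded as the family whose fiber at $\mu$ is $A_{\mu+\chi}$. Multiplication gives a Morita context
\[T^-\otimes_{\mathscr B}T^+\longrightarrow\sA,\qquad T^+\otimes_\sA T^-\longrightarrow\mathscr B.\]
Let the algebra $J$ be the cokernel of the second map.

The fibers of $T^\pm$ at any $\mu\notin K_\chi$ are $T^\pm_{\mu,\chi}$. This applies to $\lambda$, since $K_\chi\subset\Xi$. By Lemma \ref{projective}, the first map is surjective at $\lambda$, and hence near $\lambda$ by Lemma \ref{nak}. The fiber $J_\lambda$ is nonzero, since otherwise $A_\lambda$ would be Morita equivalent to $A_{\lambda+\chi}$. On the other hand, $J_\mu=0$ for $\mu\notin K_\chi\cup\Sigma$, by derived localization and \eqref{proj}. So $\Supp J\subset\Sigma$ near $\lambda$.

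Choose $y$ in an open leaf of the associated variety of $J_\lambda$. Apply the restriction functor to the Morita context, and localize at $\lambda$. The first map is still surjective, so it is an isomorphism, as in any Morita context. The rule $t^-t^+\mapsto t^+t^-$ therefore defines the first arrow of an exact sequence
\[HH_0(\sA_\dagger)\longrightarrow HH_0(\mathscr B_\dagger)\longrightarrow HH_0(J_\dagger)\longrightarrow0\]
of modules over the local ring of $\fc$ at $\lambda$. By Lemma \ref{free} and base change, the first two are free of the same finite rank.

The fiber of the third at $\lambda$ is $HH_0$ of the nonzero finite-dimensional algebra $(J_\lambda)_\dagger$. It is nonzero, because the character of the regular representation is a nonzero trace. So the determinant of the first arrow vanishes at $\lambda$. Its zero locus is the support of $HH_0(J_\dagger)$, which lies in $\Supp J$. Thus $\Sigma$ has a component of codimension one through $\lambda$, and this is a hyperplane by Theorem \ref{A}.
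\end{proof}

\subsection{Poisson homology in families}
Let $Y$ be an affine Poisson variety embedded in a vector space $V$. Etingof and Schedler define $M(Y)$ to be the quotient of $D_V$ by the right ideal generated by the functions vanishing on $Y$ and by lifts of the Hamiltonian vector fields. It is holonomic if $Y$ has finitely many leaves. For $y\in Y$, the space $\Hom(M(Y),\delta_y)$ consists of the Poisson traces supported at $y$. They conjectured that $M(\fM_0)$ is the D-module direct image $\nu_*\Omega_\fM$ of the canonical bundle, and proved this for the Hilbert scheme resolution of $\Sym^m(\C^2/G)$; see \cite[\S1.3]{ES1} and \cite{ES2}.

\begin{proposition}\label{deform}
Suppose that $M(\fM_0)\cong\nu_*\Omega_\fM$ for one resolution of $\fM_0$. Then for every resolution, every $\zeta\in\fc$ and every $y\in\sN_\zeta$, the space of Poisson traces on $\sN_\zeta$ supported at $y$ has dimension at most $\dim H^{2d}(\nu^{-1}(y);\C)$.
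\end{proposition}
\begin{proof}
Embed $\sN$ equivariantly in $V\times\fc$, where $\bS$ contracts the vector space $V$. The relative version of the definition gives a coherent $D_V\otimes\C[\fc]$-module $M$ with fibers $M_\zeta=M(\sN_\zeta)$. Let $M'$ be the relative direct image of the relative canonical bundle of $\sM$. Its derived fibers $M'_\zeta=\nu_*\Omega_{\sM_\zeta}$ lie in degree zero by semismallness, so its restriction to any line is a torsion-free module. Off the walls, $M$ and $M'$ agree.

Take a line through $\zeta$ that is not contained in a wall. Along it, $M'$ and the quotient of $M$ by its torsion are two lattices in one module, so their fibers at $\zeta$ have the same composition factors. Hence $[M'_\zeta]$ is independent of the resolution, and
\[e(\zeta):=[M_\zeta]-[M'_\zeta]\]
is the class of an actual holonomic module. By hypothesis, $e(0)=0$.

For $\zeta\ne0$, restrict to the line $\C\zeta$. The relative characteristic varieties of $M$ and $M'$ lie, fiber by fiber, in the conormal varieties to the leaves. For a torsion-free family with this property, the characteristic cycle of the special fiber is the limit of those of the general fibers \cite[\S1]{Gi}. Torsion can only increase the former. Therefore
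\[0=\CC(e(0))\ \ge\ \lim_{u\to0}\CC(e(u\zeta)).\]
The cycles $\CC(e(u\zeta))$ are the $\bS$-translates of the effective cycle $\CC(e(\zeta))$. If they were nonzero, their limit would contain the origin of $T^*V$. So $e(\zeta)=0$.

It follows that $\dim\Hom(M_\zeta,\delta_y)$ is at most the multiplicity of $\delta_y$ in $M'_\zeta$. By the decomposition theorem for semismall maps, this is $\dim H^{2d}(\nu^{-1}(y);\C)$.
\end{proof}

\section{Quiver varieties}\label{sec:quivers}
Let $\fM^\theta_\zeta(v,w)$ be the Nakajima variety of a quiver with vertex set $I$, dimension vector $v$, framing $w$, generic stability $\theta$ and moment map value $\zeta\in\C^I$. We omit $\zeta$ when it is zero and use the conical action of weight $2$. We recall the following facts; see \cite[\S2]{BL}, \cite{BC} and \cite{BS}.
\begin{itemize}
\item The Kirwan map $\kappa\colon\Z^I\to\fc_\Z$ is surjective \cite{MN3}, and varying $\zeta$ gives the pullback of $\sM$ along $\kappa$.
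\item Up to a change of $\theta$, the variety $\fM^\theta(v,w)$ depends only on the Weyl group orbit of the weight determined by $v$ and $w$.
\item The projective symplectic resolutions of $\Sym^m(\C^2/G)$ are the varieties $\fM^\theta(m\delta,e_0)$ for the McKay quiver of $G$.
\item Consider a semisimple representation $x_0\oplus\bigoplus_{s\ge1}x_s^{\oplus n_s}$, with $x_0$ the framed simple summand. Over its formal neighborhood, $\fM^\theta_\zeta(v,w)$ is symplectically isomorphic to the product of a symplectic vector space and the variety of the Ext quiver with dimension vector $(n_s)$, completed over the origin. A character $\chi\in\Z^I$ restricts to $(\chi\cdot\dim x_s)_s$. In particular, quiver varieties have conical slices.
\end{itemize}

\subsection{Dynkin quivers}

\begin{proposition}\label{dynkin}
Every quiver variety of Dynkin type satisfies the Etingof--Schedler bound.
\end{proposition}
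\begin{proof}
Let $\fM(v,w)$ be a nonempty variety for a Dynkin quiver $Q$, which we may take to be connected. We realize it as a local model in a deformation of a symmetric power, and then apply Proposition \ref{deform}.

Let $\widehat Q$ be the affine quiver of $Q$. Every weight of $Q$ is the restriction of an extremal weight of a level one module $L(\omega_j)$ for $\widehat Q$. Choose $j$ and an extremal weight $\omega'=\omega_j-u$ that restricts to $w$. The extremal vector generates the irreducible module of highest weight $w$ for $Q$. So $\omega'-v$ is a weight of $L(\omega_j)$, and it is conjugate to $\omega_j-m\delta$ for some $m\geq0$. A diagram automorphism takes $j$ to $0$. Hence $\fM^\theta(u+v,e_j)$ is a resolution of $\Sym^m(\C^2/G)$.

Let $\zeta$ be zero on $Q$ and nonzero at the extending vertex. The unframed simple representations at $\zeta$ are then the vertex simples $S_i$ of $Q$. The variety $\fM^\theta_\zeta(u,e_j)$ is a point. Let $x_0$ be the framed simple constituent of the corresponding representation. It has dimension $u-u'$, where $u'\ge0$ is supported on $Q$. The dimension formula gives
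\[0\le\dim\fM^\theta_\zeta(u-u',e_j)=-2\,w\cdot u'-(u',u'),\]
where $(\ ,\ )$ is the Cartan form. Hence $u'=0$.

The Ext quiver of $x_0\oplus\bigoplus S_i^{\oplus v_i}$ is therefore $Q$, with dimension vector $v$ and framing $w$. There is no vector space factor, because all of the summands are rigid. We obtain a point $y$ of the affinization of $\fM^\theta_\zeta(u+v,e_j)$ whose formal neighborhood is that of the cone point of $\fM(v,w)_0$. The Poisson traces supported at $y$ form the dual of $HP_0(\fM(v,w)_0)$. The fiber over $y$ is the core of $\fM(v,w)$, which is homotopy equivalent to $\fM(v,w)$. Proposition \ref{deform} gives the bound.
\end{proof}

\subsection{The localization conjecture}

\begin{proof}[Proof of Theorem \ref{C}]
Slices in Dynkin quiver varieties are again Dynkin quiver varieties, so they satisfy the Etingof--Schedler bound by Proposition \ref{dynkin}. Slices in $\Sym^m(\C^2/G)$ are products of varieties $\Sym^l(\C^2/G)$ and $\C^{2k-2}/S_k$. They satisfy it by \cite{ES1,ES2} and the K\"unneth formula. By Proposition \ref{det} and Theorem \ref{B}, the complement of $\Lambda$ is the union of the bad hyperplanes.

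We next verify the hypothesis of part 2 of Lemma \ref{monotone}. Let $\alpha\in\Delta$, let $\chi\in\Z^I$ satisfy $\alpha(\kappa\chi)\ge0$, and let $\zeta\in\C^I$ be very general in the kernel of $\alpha\circ\kappa$. Every unframed simple representation $x_s$ at $\zeta$ has $\zeta\cdot\dim x_s=0$. So the vectors $\dim x_s$ are multiples of $\alpha\circ\kappa$, all with the same sign.

In each local model, the entries of the stability parameter therefore have one sign, and the entries of the restriction of $\chi$ weakly have that sign. For such a stability parameter, stable representations are generated (or cogenerated) by the framing. The tautological bundles (or their duals) are thus globally generated, and $\cL_{\kappa\chi}$ is a product of nonnegative powers of their determinants. As the base is affine, $\cL_{\kappa\chi}$ is globally generated on $\fM^\theta_\zeta(v,w)$.

Lemma \ref{monotone} now shows that if $H_{\alpha,a}$ is bad, then so is $H_{\alpha,a-1}$. By Lemma \ref{finite}, the bad hyperplanes make up finitely many sets $D_{\alpha_i,a_i}$ with $a_i\in\Q$.

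It remains to see that each $\alpha\in\Delta$ is itself effective. In our cases $\dim x_s$ is a real root or $\delta$, so it is indivisible and equals $\pm\alpha\circ\kappa$. The nontrivial local models are cotangent bundles of Grassmannians and products of Hilbert schemes of points in the plane. Each contains a curve of degree one with respect to the ample tautological determinant. This curve has class $\alpha$, and it specializes to an effective cycle in $\fM$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Write $\fM$ as a reduction of $T^*R$ by $\prod\operatorname{GL}(v_i)$, with Lie algebra $\mathfrak g$. Let $C$ be the Cartan matrix. We may assume that $w-Cv\ge0$ in the Dynkin case, and that $(v,w)=(m\delta,e_0)$ in the other case. The moment map is then flat \cite{CB}. For a character $c$ of $\mathfrak g$, the quantum Hamiltonian reduction $U_c$ is the section ring of a quantization of $\fM^\theta(v,w)$, for every generic $\theta$. Its period is a surjective affine function of $c$ \cite[\S3.4]{BPW}. By Theorem \ref{A} and Proposition \ref{det}, it suffices to find, for each $c$, a generic $\theta$ for which $\Gamma$ is exact.

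For a cocharacter $\beta$ of a maximal torus, put
\[s(\beta)=\tfrac12\sum|\text{weights of $\beta$ on }R|-\tfrac12\sum|\text{weights of $\beta$ on }\mathfrak g|.\]
McGerty and Nevins \cite[\S1.2]{MN2} prove that $\Gamma$ is exact if $c(\beta)\notin s(\beta)+\Z_{\ge0}$ for every Kirwan--Ness cocharacter $\beta$ of $\theta$. We fix signs so that these cocharacters satisfy $\theta(\beta)<0$.

If $\beta$ has weight $\pm1$ on a subspace with dimension vector $u\ne0$ and weight $0$ on a complement, then
\[2s(\beta)=u\cdot(w-Cv)+u\cdot Cu,\]
which is positive in both of our cases. The function $s$ is linear on each cone determined by an ordering of $0$ and the weights of $\beta$, and these cones are spanned by cocharacters of the above kind. So $s(\beta)\ge\epsilon\|\beta\|$ for some $\epsilon>0$ and all $\beta$. Choose a generic rational $\theta$ within distance $\epsilon$ of $\operatorname{Re}c$. Then $\operatorname{Re}c(\beta)<s(\beta)$ whenever $\theta(\beta)<0$, so $\Gamma$ is exact.

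For wreath products, $U_c$ is the spherical symplectic reflection algebra (see \cite[\S3.3]{BPW}). A parameter is aspherical exactly when this algebra has infinite global dimension \cite[Theorem 5.5]{Et}.
\end{proof}

We end by showing that any proof of \eqref{conj} in general must use the smoothness of $\fM$ in an essential way.

\begin{example}\label{orbifold}
Let $\sigma$ act on $T^*\mathbb P^1\times T^*\mathbb P^1$ through $z\mapsto-z$ on both projective lines. It has four fixed points, so the quotient is a $\Q$-factorial terminal symplectic variety. A module over a quantization of this orbifold is a $\sigma$-equivariant $\cD_{(\lambda_1,\lambda_2)}$-module, and the sections functor is $\Gamma(-)^\sigma$.

Suppose that $\lambda_1,\lambda_2\notin\Z_{\le0}$. By \cite{BB}, these modules are the equivariant modules over a central quotient of $U(\mathfrak{sl}_2)\otimes U(\mathfrak{sl}_2)$. The sections functor is exact, and it kills a module exactly when $\sigma$ acts on that module by $-1$. Since $\sigma$ negates the root vectors, they must then act by zero. So the module is a sum of trivial representations, and a nonzero such module exists precisely when $(\lambda_1,\lambda_2)=(1,1)$. Thus $(1,1)$ is an isolated point of the locus in $\C^2$ where localization fails.
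\end{example}

\end{document}
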